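\documentclass[reqno,oneside,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{mcor}[mthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exas}[thm]{Examples}

\newcommand{\kk}{\Bbbk}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\bbA}{{\mathbb A}}
\newcommand{\GGG}{{\mathcal G}}
\newcommand{\UUU}{{\mathcal U}}
\newcommand{\OOO}{{\mathcal O}}
\newcommand{\bK}{{\mathbf K}}
\newcommand{\bB}{{\mathbf B}}
\newcommand{\bM}{{\mathbf M}}
\newcommand{\bN}{{\mathbf N}}
\newcommand{\bD}{{\mathbf D}}
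\newcommand{\bP}{{\mathbf P}}
\newcommand{\bL}{{\mathbf L}}
\newcommand{\lie}{{\mathfrak g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ps}{\par\smallskip}
\newcommand{\summary}[1]{\begin{center}\begin{minipage}{12cm}\textit{#1}\end{minipage}\end{center}\smallskip}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ddiv}{div}

\title[Lie--Kolchin and Mordell--Weil theorems]{Lie--Kolchin and Mordell--Weil Theorems\\ for Automorphism Groups of Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be an irreducible variety in characteristic zero. We prove that every finitely generated solvable subgroup of $\Aut(X)$ is an extension of a polycyclic group by a unipotent group. More generally, a solvable subgroup defined over a finitely generated field is contained, up to a polycyclic quotient, in an increasing union of connected solvable algebraic subgroups.

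The main step is a Mordell--Weil theorem for $\Bir(X)$: over a finitely generated field, a commutative group of birational transformations is finitely generated modulo the points of an affine algebraic group over a field of invariants. We deduce that, over such a field and in any dimension, a solvable group of birational transformations is obtained from a polycyclic one by a tower of fibrations in tori and affine spaces.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We fix an algebraically closed field $\kk$ of characteristic zero and an irreducible variety $X$ over $\kk$. It may be singular, and it need not be affine or complete. We write $\Aut(X)$ and $\Bir(X)$ for its groups of automorphisms and of birational transformations.

\subsection{Solvable groups which are not connected}
Cantat, Kraft, Regeta and van Santen \cite{CKRS} showed that \emph{connected} solvable subgroups of $\Aut(X)$ behave like algebraic groups. Their derived length is at most $\dim(X)+1$, and each of them lies in a Borel subgroup. If $X$ is quasi-affine, they are \emph{nested}, i.e.\ increasing unions of algebraic subgroups, and they are semi-direct products of a torus and a unipotent group.

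Our aim is to describe solvable subgroups with no connectedness assumption. A H\'enon map lies in no connected solvable subgroup, so a discrete part is unavoidable. We show that this part is \emph{polycyclic}: it is solvable and all its subgroups are finitely generated.

\begin{defn}
A subgroup $\Gamma\subseteq\Bir(X)$ is \emph{finitely defined} if $X$ and all elements of $\Gamma$ are defined over one finitely generated subfield of $\kk$.
\end{defn}

Finitely generated groups and their subgroups are finitely defined. So are all subgroups of $\Aut(\bbA^n_\QQ)$ and $\Bir(\PP^n_\QQ)$.

\begin{mthm}\label{A}
Let $\Gamma\subseteq \Aut(X)$ be a finitely defined solvable subgroup. There are connected solvable algebraic subgroups $G_1\subseteq G_2\subseteq\cdots$ of $\Aut(X)$ such that $\GGG=\bigcup_iG_i$ is normalized by $\Gamma$ and $\Gamma/(\Gamma\cap\GGG)$ is polycyclic.
\end{mthm}

The results of \cite{CKRS} apply to $\GGG$. In particular, $\Gamma$ lies in a Borel subgroup up to a polycyclic quotient.

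By the Lie--Kolchin--Mal'cev theorem, a finitely generated solvable linear group is unipotent-by-polycyclic. The same holds on every variety.

\begin{mcor}\label{B}
A finitely generated solvable subgroup $\Gamma\subseteq\Aut(X)$ has a normal subgroup with polycyclic quotient which is contained in an increasing union of unipotent algebraic subgroups of $\Aut(X)$. Thus $\Gamma$ is (locally nilpotent)-by-polycyclic, and it is polycyclic if the additive group does not act non-trivially on $X$.
\end{mcor}

Both statements are proven in \S\,\ref{proofA}.

\begin{exas}
(1) The wreath product $\ZZ\wr Q$ with $Q=\ZZ\wr\ZZ$ acts faithfully by automorphisms on no irreducible variety over $\kk$. Indeed, $(q-1)^m\neq0$ in $\ZZ[Q]$ for all $q\ne1$ and $m\geq 1$. So a locally nilpotent normal subgroup lies in the base $\ZZ[Q]$, and the quotient by it maps onto the non-polycyclic group $Q$. Yet the maps
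\[
(x+1,y,z),\qquad (x,xy,z),\qquad (x,y,(y-x-\tfrac12)z)
\]
generate a copy of $\ZZ\wr Q$ in $\Bir(\bbA^3_\QQ)$, because the first two generate $Q$ and the curve $y=x+\frac12$ has trivial stabilizer in $Q$.

(2) Wright \cite{Wr} constructed commutative torsion subgroups of $\Aut(\bbA^2_{\mathbb C})$ which have unbounded degree and preserve no fibration (see also \cite{De}). They show that ``finitely defined'' cannot be omitted from Theorem~\ref{A}.
\end{exas}

\subsection{Commutative groups of birational transformations}
In the next two theorems, $\FF$ is a finitely generated field of characteristic zero, $X$ is a geometrically irreducible variety over $\FF$, and $\Bir_\FF(X)$ is the group of birational transformations defined over $\FF$. The obvious commutative subgroups which are not finitely generated come from the points of affine algebraic groups, like $\{(x,y)\mapsto(x,a(x)y)\mid a\in\FF(x)^\times\}$. There are essentially no others.

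\begin{mthm}\label{C}
Let $\Gamma\subseteq\Bir_\FF(X)$ be a commutative subgroup.
\begin{enumerate}[\rm (1)]
\item There are a field $\FF\subseteq\LL\subseteq\FF(X)$ and a connected commutative affine algebraic group $G$ over $\LL$ such that $\FF(X)$ is the function field of a $G$-torsor and $\Gamma/(\Gamma\cap G(\LL))$ is finitely generated. The normalizer of $\Gamma$ preserves $\LL$ and normalizes $G$.
\item Assume that the centralizer of $\Gamma$ in $\Bir_\FF(X)$ fixes no non-constant rational function, for instance that $\Gamma$ has a dense orbit. Then $\Gamma/(\Gamma\cap G_0)$ is finitely generated for some connected commutative algebraic subgroup $G_0\subseteq\Bir(X)$ defined over $\FF$.
\end{enumerate}
\end{mthm}

For translations of an abelian variety, Assertion (1) is the Mordell--Weil--N\'eron theorem, which is used in the proof.

\subsection{Solvable groups of birational transformations}

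\begin{mthm}\label{D}
Let $\Gamma\subseteq\Bir_\FF(X)$ be a solvable subgroup. There is a sequence of dominant $\Gamma$-equivariant rational maps
\[
X=X_0\dashrightarrow X_1\dashrightarrow\cdots\dashrightarrow X_m\qquad(m\geq0)
\]
such that $\Gamma$ acts on $X_m$ through a polycyclic group, and the generic fiber of each map is birational to a torsor under a torus or a vector group normalized by $\Gamma$.
\end{mthm}

So a solvable group preserving no fibration is polycyclic, or is conjugate over $\bar\FF$ to a group of affine transformations of $\bbA^n$ or of automorphisms of the variety $\mathbf G_m^n$.

\subsection{Earlier work}
For projective $X$, the group $\Aut(X)/\Aut(X)^\circ$ acts on the N\'eron--Severi lattice with finite kernel, and Theorem~\ref{A} follows from Mal'cev's theorem on solvable subgroups of $\GL_r(\ZZ)$; see \cite{DS,Zh} for finer results. For the plane, precise classifications are known \cite{Wr,La,De,Ur,Zhao}. They rely on actions on trees and hyperbolic spaces. For open varieties and birational groups of higher dimension, the structure results we know concern connected groups \cite{CKRS}, or bound the derived length of groups which are assumed to be nilpotent or polycyclic \cite{Ab,Go}.

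Several ideas are borrowed. The separate treatment of rationally connected and non-uniruled varieties, with class groups for the latter, follows Prokhorov and Shramov \cite{PS}. The action on the set of all prime divisors was studied in \cite{CC,LU}. Siu's inequality was applied to degrees in \cite{Da}. The induction of \S\,\ref{small} is modelled on the proof that rationally connected Calabi--Yau pairs are bounded \cite{BDS,Bi3}, with a correction term as in \cite{FM}. It rests on Birkar's boundedness theorems.

\subsection{Organization of the paper}
Section~\ref{prelim} contains preliminaries. In \S\,\ref{small} and \S\,\ref{slow} we use the minimal model program to show that a group with slowly growing degrees either preserves a fibration or preserves the set of prime divisors of a projective model, enlarged by finitely many elements. We also show that a commutative group has slowly growing degrees up to a finitely generated quotient. Theorem~\ref{C} is proven in \S\,\ref{comm}, and the results on solvable groups in \S\,\ref{solv}.

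\subsection*{Notation}
We work with automorphisms of function fields. A subfield of a field $\KK$ is \emph{closed} if it is algebraically closed in $\KK$. A subgroup of a solvable group is \emph{large} if it is normal and the quotient is polycyclic. A finite intersection of large subgroups is large.

\section{Invariants, divisors and bounded groups}\label{prelim}
\summary{We collect finiteness properties of groups acting on finitely generated fields, and give criteria for such a group to have bounded degree.}

In this section $\KK$ is finitely generated over $\QQ$ and $\FF\subseteq \KK$ is a closed subfield. We use three known results.
\begin{enumerate}
\item[(F1)] A solvable group of automorphisms of a polycyclic group is polycyclic \cite[Ch.~2]{Se}.
\item[(F2)] The $\FF$-points of an abelian variety, and the divisor classes of a normal variety over $\FF$, form finitely generated groups \cite{Lang}.
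\item[(F3)] The finite subgroups of $\Aut(\KK/\FF)$ have bounded order (\cite[Theorem~1.4]{PS} with \cite{Bi1}).
\end{enumerate}

\subsection{Reduction to finitely generated subgroups}

\begin{lem}\label{witness}
Let $\Gamma\subseteq\Aut(\KK/\FF)$ act semilinearly on a finite dimensional $\KK$-vector space $V$. There is a finitely generated subgroup $H\subseteq\Gamma$ such that $\KK^H=\KK^\Gamma$ and every $H$-stable subspace of $V$ is $\Gamma$-stable.
\end{lem}
\begin{proof}
Choose $H$ finitely generated with $\KK^H$ of minimal transcendence degree. The algebraic closure $\LL$ of $\KK^H$ in $\KK$ is unchanged when finitely many generators are added to $H$. Hence $\LL$ is $\Gamma$-stable and the image of $\Gamma$ in $\Aut(\LL)$ is locally finite. It is finite by (F3). Enlarging $H$ until it has the same image, we get $\KK^H=\KK^\Gamma$.

Using exterior powers, it remains to treat stable lines. The $H$-stable lines of a given isomorphism type form a projective space $\PP^{m_i-1}(\KK^H)$, and $\sum m_i\le\dim V$. If $H$ is enlarged, each of these spaces is replaced by a collection of independent linear subspaces. So $\sum m_i^2$ drops whenever a stable line is lost, and the process stops.
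\end{proof}

\subsection{Sets of prime divisors}\label{divisors}
A \emph{prime divisor} of $\KK/\FF$ is a normalized divisorial valuation. For a normal model $W$, let $\Sigma_W$ be the set of those which appear on $W$. A set $\Sigma$ of prime divisors is \emph{admissible} if it differs from $\Sigma_W$ by finitely many elements; this does not depend on $W$. The group $\Cl(\Sigma)=\ZZ^{(\Sigma)}/\ddiv(\KK^\times)$ is then finitely generated by (F2). An admissible set is \emph{complete} if, after extension to $\bar\FF$, it contains $\Sigma_Y$ for some normal projective model $Y$.

Let $\LL\supseteq\FF$ be a closed subfield. A prime divisor $E$ of $\KK$ is \emph{horizontal} if it is trivial on $\LL$. Otherwise it restricts to $m_ED$ for a prime divisor $D$ of $\LL$ and an integer $m_E\geq1$, and we say that $E$ lies \emph{over} $D$. If $\Sigma$ is admissible, its horizontal elements form an admissible set $\Sigma^h$ for $\KK/\LL$, and the other elements lie over an admissible set $\Sigma_\LL$ for $\LL/\FF$.

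If $H$ is generated by a finite symmetric set $S$, then
$\partial=\bigcup_{s\in S}(s\Sigma_W\,\triangle\,\Sigma_W)$ is finite. An $H$-orbit which misses $\partial$ is contained in $\Sigma_W$ or disjoint from it. The next lemma is a variant of the finiteness of invariant hypersurfaces \cite{BRS,Ca1}.

\begin{lem}\label{periodic}
If $H$ is finitely generated and $\KK^H=\FF$, then only finitely many $H$-orbits meet $\Sigma_W$ in a non-empty finite set.
\end{lem}
\begin{proof}
Take $W$ projective. If the lemma fails, $\Sigma_W$ contains infinitely many finite orbits. Their sums generate a group of invariant divisors of infinite rank, and by (F2) the principal ones $\ddiv(\varphi)$ still form a group of infinite rank. The divisor of $s(\varphi)/\varphi$ on $W$ is supported on $\partial$. So on a subgroup of infinite rank all these quotients are constant. We obtain infinitely many eigenfunctions of $H$ which are multiplicatively independent modulo $\FF^\times$. They satisfy an algebraic relation. By the independence of characters, two monomials of this relation have the same character, and their quotient is a non-constant invariant.
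\end{proof}

\subsection{Bounded groups}
The \emph{height} of $\varphi\in\KK$ is the degree of its divisor of poles on a fixed polarized model. Given a group $H$, the functions whose orbit has bounded height form a closed subfield, which is independent of the model. If this field is $\KK$, we say that $H$ is \emph{bounded}; equivalently, $H$ has bounded degree. In that case $H$ is dense in an algebraic subgroup $\overline H$ of the group of birational transformations, and $\overline H$ acts regularly on a smooth projective model (\cite{We}, see \cite[\S\,2]{Ca2} and \cite{Brion}).

A group is \emph{locally bounded} if its finitely generated subgroups are bounded. It is \emph{neat} if, in addition, each of them lies in a finitely generated subgroup $H$ with $\overline H$ connected. For non-faithful actions these words refer to the image.

\begin{lem}\label{neat}
A locally bounded group $N\subseteq\Aut(\KK/\FF)$ has a neat subgroup $N^\circ$ of finite index which is normalized by the normalizer of $N$.
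\end{lem}
\begin{proof}
Let $\tilde\KK$ be the function field of the bundle of tangent frames of a smooth model. Let $\LL$ be the algebraic closure of $\tilde\KK^N$ in $\tilde\KK$, and let $N^\circ$ be the kernel of the action on $\LL$. It has finite index. By Lemma~\ref{witness}, it is exhausted by finitely generated subgroups $H$ with $\tilde\KK^H=\LL$. Since $\LL$ is closed, Rosenlicht's theorem shows that the $\overline H$-orbit of a general frame is irreducible. The stabilizer of a frame acts faithfully and unipotently on a space of jets, so it is connected. Hence $\overline H$ is connected.
\end{proof}

\subsection{Equivariant bundles}\label{bundles}
Let $\Gamma$ act on $\LL/\FF$ and preserve an admissible set $\Sigma_\LL$. A \emph{$\Gamma$-bundle} is a finite dimensional $\LL$-vector space $V$ with a semilinear action and an invariant family of lattices $V_D$, $D\in\Sigma_\LL$, almost all of which are spanned by one fixed basis. Quotients and determinants of $\Gamma$-bundles are $\Gamma$-bundles. The horizontal divisors of $\PP(V)$ and the special fibers of the $\PP(V_D)$ form an invariant admissible set for the function field of $\PP(V)$.

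Suppose that $\Gamma$ acts on $\KK$, preserving an admissible set $\Sigma$ and a closed subfield $\LL$, and let $d$ be the transcendence degree of $\KK/\LL$. Then \emph{every stable finite dimensional $\LL$-subspace $V$ of $\KK$, or of $\bigwedge^d\Der(\KK/\LL)$, is a $\Gamma$-bundle.} Indeed, let $V_D$ consist of the functions, or relative anticanonical sections, which are regular along the finitely many $E\in\Sigma$ over $D$. The generic fiber stays integral over the completion of $\LL$ at $D$. So the order along $E$ defines a norm on the completion of $V$, and $V_D$ is a lattice. For almost all $D$ the fiber is integral and a given basis remains independent on it.

A subgroup $H$ is \emph{bounded on $V$} if it is bounded on $\LL$ and its matrix entries in a basis of $V$ have bounded height. We shall use the following criterion, which holds because the poles of the entries along $\Sigma_\LL$ are controlled by the lattices $V_D$.
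\begin{enumerate}
\item[$(*)$] Assume that $H$ is bounded on $\LL$, acts regularly on a projective model $B$ of $\LL$, and fixes every $D\in\Sigma_B\setminus\Sigma_\LL$. Then $H$ is bounded on $V$ if and only if its matrix entries have bounded pole order along each such $D$, that is, if and only if it preserves a lattice at each such $D$.
\end{enumerate}

\begin{lem}\label{line}
Let $N$ be neat on $\LL$, and let $V$ be an $N$-bundle of rank one. The elements $g$ such that $\langle g\rangle$ is bounded on $V$ form the kernel of a homomorphism $N\to\ZZ^r$. Every finitely generated subgroup of this kernel is bounded on $V$.
\end{lem}
\begin{proof}
We extend scalars to $\bar\FF$. Write $V=\LL e$ and $g(e)=c_ge$. Let $H\subseteq N$ be finitely generated with connected closure, acting on a smooth projective model $B$. The finite set $\Sigma_B\setminus\Sigma_\LL$ is invariant, hence pointwise fixed. If $M$ is the divisor of $e$ on $\Sigma_B\cap\Sigma_\LL$, then
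\[
\ddiv(c_g)=gM-M+D_g\qquad(g\in H)
\]
with $D_g$ supported on $\Sigma_B\setminus\Sigma_\LL$. The map $g\mapsto D_g$ is additive. The divisors $gM-M$ are numerically trivial, hence so are the $D_g$.

The divisors $gM$ have bounded multiplicity along any given prime divisor $v$ of $\LL$. Therefore
\[
\chi_v(g):=\lim_{m\to\infty} v(c_{g^m})/m=v(D_g).
\]
This defines homomorphisms $\chi_v\colon N\to\ZZ$, independent of $H$ and $B$. They vanish on elements bounded on $V$, and $\chi_v=0$ for $v\in\Sigma_\LL$. Fix a normal projective model $B_0$, and suppose that $\chi_v(g)=0$ for the finitely many $v\in\Sigma_{B_0}\setminus\Sigma_\LL$. On a common resolution, the pull-back of $D_g$ is numerically trivial and exceptional over $B_0$. So $D_g=0$ by the negativity lemma. For such $g\in H$, the height of $c_g$ is bounded.
\end{proof}

\section{Pairs with a small adjoint class}\label{small}
\summary{We show that a pair whose adjoint class is pseudo-effective, but small on sufficiently many curves, has a model in a bounded family.}

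In this section $\KK$ is a function field of dimension $d$ over an algebraically closed field $k$ of characteristic zero.

\subsection{Results from birational geometry}
A \emph{b-divisor} $\bD$ is a $\QQ$-valued function on the prime divisors of $\KK$ whose trace $\bD_W$ on each model is a divisor. The canonical b-divisor is denoted by $\bK$. A \emph{nef} b-divisor is the pull-back of a nef $\QQ$-divisor on a projective model. A \emph{pair} $(Z,\Delta+\bM)$ is a generalized pair in the sense of \cite{BZ}, with a $\QQ$-divisor $\Delta\ge0$ and a nef b-divisor $\bM$. If $\bM$ is big and the pair is klt, we may replace $\bM$ by a suitable effective divisor, so \cite{BCHM} applies. This gives the following.
\begin{enumerate}
\item[(MF)] Let $W$ be smooth and projective with $K_W$ not pseudo-effective, and let $\bM$ be nef and big and pulled back from $W$. Let $s$ be the least number such that $K_W+s(\Delta+\bM_W)$ is pseudo-effective, and assume that $(W,s\Delta)$ is klt. Then $s\in\QQ$, and there are a birational contraction $W\dashrightarrow X'$ and a $\QQ$-factorial Mori fiber space $\pi\colon X'\to T$ with $K_{X'}+s(\Delta_{X'}+\bM_{X'})\sim_\QQ\pi^*P$ and $P$ nef. Log discrepancies do not decrease from $W$ to $X'$.
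\end{enumerate}
(Take a good minimal model, and then run a minimal model program over its ample model with a smaller coefficient than $s$.)

We need four theorems of Birkar. In (B2)--(B4), $(Z,\Delta+\bM)$ is an $\eps$-lc pair of dimension $d$, and $f\colon Z\to T$ is a contraction such that $-K_Z$ is big over $T$ and $K_Z+\Delta+\bM_Z\sim_\QQ f^*P$. In (B2) and (B3), $T$ is projective and carries a very ample divisor $A$ with $A^{\dim T}\le r$ and $A-P$ ample.
\begin{enumerate}
\item[(B1)] Canonical Fano varieties of dimension at most $d$ are bounded \cite[Theorem~1.1]{Bi1}.
\item[(B2)] If $0\le\Delta_1\le\Delta$ and the non-zero coefficients of $\Delta_1$ are at least $1/2$, then $(Z,\Delta_1)$ is log bounded in terms of $d,r,\eps$ \cite[Theorem~2.3]{Bi2}.
\item[(B3)] There is $\lambda=\lambda(d,r,\eps)>0$ such that $(Z,\Delta+\lambda D+\bM)$ is klt for every $\QQ$-Cartier $D\geq0$ with $f^*A-D$ pseudo-effective \cite[Theorem~2.4]{Bi2}.
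\item[(B4)] If $\bM$ is big, the lc threshold of $f^*D$ over the generic point of any prime divisor $D\subset T$ is at least some $\delta=\delta(d,\eps)>0$. This is \cite[Theorem~1.1]{Bi3}, applied to an ordinary $\eps/2$-lc pair obtained by replacing $\bM$ with an effective divisor.
\end{enumerate}
We say that a pair $(Z,\Delta+\bM)$ has \emph{type $(r,\eps)$} if it is projective, $\QQ$-factorial and $\eps$-lc, and $A-(K_Z+\Delta+\bM_Z)$ is ample for some very ample $A$ with $A^{\dim Z}\le r$.

\subsection{Test curves}
A \emph{moving curve} $C$ is the general member of an irreducible dominant family of non-constant maps from smooth connected projective curves to a projective model of $\KK$. A model is \emph{adapted} to $C$ if $C$ avoids any prescribed closed subset of codimension two. Such models exist: extract the valuations induced by the finitely many divisors of the total space of the family which are mapped to codimension at least two. All higher models are then adapted. For a b-divisor we put $\bD\cdot C=\bD_W\cdot C$, where $W$ is any smooth adapted model.

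The functions which are constant along $C$ are its \emph{first integrals}; they form a closed subfield. If a subfield $\KK'\supseteq k$ does not consist of first integrals, then $C$ is also a moving curve of $\KK'$.

\begin{defn}
A moving curve $C$ is a \emph{test curve} if $\bK_{\KK'}\cdot C\le-1$ for every such subfield $\KK'$, including $\KK$.
\end{defn}

\begin{lem}\label{test}
Let $\pi\colon X'\to T$ be a $\QQ$-factorial Mori fiber space with canonical singularities and function field $\KK$. There is a test curve $C$, contracted by $\pi$, such that $X'$ is adapted to $C$ and $-K_{X'}\cdot C\le c_d$. The constant $c_d$ depends only on $d$.
\end{lem}
\begin{proof}
Let $\Phi$ be a general fiber. By (B1), a fixed multiple of $-K_\Phi$ is very ample of bounded degree. Let $C$ be a general complete intersection curve for this linear system. We only have to check that it is a test curve.

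Let $\psi\colon X'\dashrightarrow V$ be a dominant map to a smooth projective variety which does not contract $C$. Put $D=\psi^*K_V$ and $e=\dim V$. On the smooth locus of $\Phi$, the sheaf $\Omega^e_{X'}$ is filtered by sums of the sheaves $\Omega^i_\Phi$. So the inclusion $\OOO(D)\subseteq\Omega^{[e]}_{X'}$ gives a non-zero map $\OOO(D|_\Phi)\to\Omega_\Phi^{[i]}$, where $i=\dim\psi(\Phi)\ge1$.

The relative Picard number is one, so $D|_\Phi\equiv-\mu K_\Phi$ for some $\mu$. If $\mu>0$, the Bogomolov--Sommese inequality $\kappa(D|_\Phi)\le i$ \cite[Theorem~7.2]{GKKP} forces $i=\dim\Phi$. Then $K_\Phi$ is big, which is absurd. If $\mu=0$, then $D|_\Phi$ is torsion, and the associated cyclic cover is a klt Fano variety with a non-zero reflexive $i$-form. But such a variety is rationally connected \cite{QZ}, hence has no reflexive forms \cite[Theorem~5.1]{GKKP}. Thus $\mu<0$, and the integer $D\cdot C$ is negative.
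\end{proof}

\subsection{Bounded models}

\begin{prop}\label{model}
Given $d$ and $0<\eps\leq 1/2$, there are $\eta,\eps',r>0$ with the following property. Let $\bB$ be a b-divisor with values in $[0,1-\eps]$, and let $\bM$ be a nef b-divisor. Assume that
\begin{enumerate}[\rm (i)]
\item $\bK+\bB+\bM$ is pseudo-effective on every smooth projective model;
\item there are finitely many test curves $C_i$, with no common non-constant first integral, such that $(\bK+\bB+\bM)\cdot C_i<\eta$.
\end{enumerate}
Then there is a pair $(Z,\Delta+\bM)$ of type $(r,\eps')$ with function field $\KK$ and $\Delta\geq\bB_Z$.
\end{prop}
\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. We may assume that $\bM$ is big. Indeed, adding a small ample divisor from some model preserves (i) and (ii), and at the end a general member of it, with small coefficients, can be moved into $\Delta$.

\ps
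(a) \emph{A Mori fiber space.} Choose a model $W$ adapted to all $C_i$ such that $(W,\bB_W)$ is log smooth and $\bM$ is pulled back from $W$. Since $K_W\cdot C_i\le-1$, the threshold $s$ of (MF) for $\Delta=\bB_W$ satisfies
\[
1/(1+\eta)\le s\le1 .
\]
Let $\pi\colon X'\to T$ and $P$ be as in (MF), and let $\bP$ be the b-divisor defined by $P$. Let $a$ be the log discrepancy function of $(X',s\bB_{X'}+s\bM)$, and put $b=1-s\bB$. Then $a\geq\eps$ and $\eps\le b\le 1$. Moreover $a\ge b$ on $\Sigma_W$, $a=b$ on $\Sigma_{X'}$, and
\begin{equation}\label{up}
\bK+s\bB+s\bM\sim_\QQ\pi^*\bP+(a-b).
\end{equation}
For a prime divisor $D$ of $k(T)$, let $t(D)$ be the minimum of $a(E)/m_E$ over all $E$ over $D$. The canonical bundle formula \cite[Theorem~1.4]{Fi} says that
\[
\bP\sim_\QQ\bK_{k(T)}+(1-t)+\bN\quad\text{with $\bN$ nef.}
\]

\ps
(b) \emph{Changing the base.} Let $T'$ be a normal quasi-projective model of $k(T)$. Let $\bD$ be a b-divisor over $T'$ such that $\bP+\bD$ is the pull-back of a $\QQ$-Cartier divisor $P'$ on $T'$. Put $a'(E)=a(E)-m_E\bD(D)$ if $E$ lies over $D$, and $a'(E)=a(E)$ if $E$ is horizontal. Assume that $a'>0$ over $T'$, and that over each $D\in\Sigma_{T'}$ there is an $E$ with $a'(E)\le b(E)$. We claim that $a'$ is the log discrepancy function of a $\QQ$-factorial pair $(Z,\Delta_0+s\bM)$ with a contraction $f\colon Z\to T'$ such that
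\[
\Delta_0\geq s\bB_Z\quad\text{and}\quad K_Z+\Delta_0+s\bM_Z\sim_\QQ f^*P'.
\]
Note that $-K_Z$ is then big over $T'$.

Take a sufficiently high log smooth model $W'$, projective over $T'$, which carries such an $E$ for every $D$. This is possible, because for almost all $D$ the fiber has $a'=b=1$. On $W'$ put $R=\max(a'-b,0)$. The boundary $1-a'+R$ is klt and at least $s\bB_{W'}$, and
\[
K_{W'}+(1-a'+R)+s\bM_{W'}\sim_{\QQ,T'}R .
\]
On the generic fiber, $R$ is exceptional over $X'$, so local sections of multiples of $R$ over $T'$ come from $k(T)$. They have no poles on $T'$, because $R$ misses a divisor over each $D$. Hence $R$ vanishes on a good minimal model $Z$ over $T'$. This proves the claim.

\ps
(c) \emph{A boundary on the base.} Define
\[
\theta(D)=\max\Big(0,\ \inf_{E\text{ over }D}\frac{a(E)-b(E)}{m_E}\Big),\qquad \bB'=1-t+\theta .
\]
The infimum is attained. Indeed, a divisor computing $t(D)$ gives a value $\theta_1<t(D)$. Every $E$ giving a value at most $\theta_1$ satisfies $a(E)-\theta_1m_E\le1$. There are finitely many such $E$, since $a-\theta_1m$ is the log discrepancy function of a sub-klt pair over the generic point of $D$ \cite[Proposition~2.36]{KM}. Also, $\theta$ vanishes on almost all divisors of any model, so $\bB'$ is a b-divisor.

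By construction, $a(E)-\theta(D)m_E\geq\eps$ for all $E$ over $D$, and $a(E)-\theta(D)m_E\le b(E)$ for at least one of them. The second fact gives $\bB'(D)\geq0$. Apply (b) to a small smooth neighborhood $T'$ of the generic point of $D$, with $\bD$ the pull-back of $\theta(D)D$. The resulting pair is $\eps$-lc, and its lc threshold over $D$ is $t(D)-\theta(D)$. By (B4), $\bB'$ has values in $[0,1-\delta]$.

\ps
(d) \emph{The hypotheses descend.} We have $\bK_{k(T)}+\bB'+\bN\sim_\QQ\bP+\theta$, which is pseudo-effective. The curves $C_i$ which are not contracted by $\pi$ are test curves of $k(T)$ with no common non-constant first integral. Compute on adapted models of $\KK$ and $k(T)$. A divisor $E$ met by $C_i$ belongs to $\Sigma_W$, so $a(E)-b(E)\geq0$. If $E$ lies over $D$, it follows that $a(E)-b(E)\geq m_E\theta(D)$. Hence $\theta\cdot C_i\le(a-b)\cdot C_i$, and \eqref{up} gives $(\bP+\theta)\cdot C_i<\eta$.

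If $\eta$ is small, induction provides a pair $(T',\Delta'+\bN)$ with $\Delta'\geq\bB'_{T'}$, whose type depends only on $d$ and $\eps$. Let $t'$ be its log discrepancy function, and $A'$ its very ample divisor.

\ps
(e) \emph{A bounded model for $s\bM$.} Apply (b) with $\bD=t-t'$, so that $P'\sim_\QQ K_{T'}+\Delta'+\bN_{T'}$. The hypotheses hold, because $a'(E)\geq m_Et'(D)$ for $E$ over $D$, and $\bD\geq\theta$ on $\Sigma_{T'}$. We obtain $f\colon (Z,\Delta_0+s\bM)\to T'$, with log discrepancies bounded away from zero.

Add to $\Delta_0$ one half of the pull-back of a general member of $|A'|$, and apply (B2). This gives a very ample $A_0$ on $Z$ with $A_0^d$ and $A_0^{d-1}\cdot f^*A'$ bounded. By the Hodge index inequalities, $A=A_0+f^*A'$ has bounded degree. So $A$ shows that $(Z,\Delta_0+s\bM)$ has a type $(r_1,\eps_1)$ depending only on $d$ and $\eps$.

\ps
(f) \emph{From $s$ to $1$.} Choose an effective divisor $\QQ$-linearly equivalent to $\bM$ on a high model, and let $M$ be its image on $Z$. By adjunction, $(A-K_Z)\cdot A^{d-1}\le dr_1+2$. As we may assume $s\geq1/2$, the divisor $\bB_Z+M$ has degree at most $m=2\lceil dr_1+2\rceil$. So there is $\Theta\geq0$ with $\bB_Z+M+\Theta\sim_\QQ mA$.

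Apply (B3) to the identity of $Z$, and assume $\eta\le\lambda(d,r_1,\eps_1)/2m$. Since $1-s\le\eta$, the pair
\[
\big(Z,\ \Delta_0+(1-s)(\bB_Z+M+\Theta)+s\bM\big)
\]
is $\eps_1/2$-lc. Replacing $(1-s)M$ by $(1-s)\bM$ does not decrease log discrepancies. Thus $\Delta=\Delta_0+(1-s)(\bB_Z+\Theta)\geq\bB_Z$ and the very ample divisor $(m+1)A$ have the required properties.
\end{proof}

\section{Groups of slow growth}\label{slow}
\summary{We study degrees relative to an invariant subfield, on which the group may act non-trivially.}

Let $\LL\subsetneq\KK$ be a closed subfield of a finitely generated field over $\QQ$. Fix a smooth projective model $X_\LL$ of $\KK/\LL$, of dimension $d$, and a very ample divisor $A$ on it, viewed as a b-divisor. Automorphisms of $\KK$ which preserve $\LL$ act on the b-divisors of $\KK/\LL$ and preserve intersection numbers. Put $\deg(g)=gA\cdot A^{d-1}$.

Siu's inequality \cite[Theorem~2.2.15]{Laz} says that for nef $P$ and big nef $Q$
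\[
P\le d\,\frac{P\cdot Q^{d-1}}{Q^d}\,Q ,
\]
meaning that the difference is pseudo-effective. It implies $\deg(gh)\le d\deg(g)\deg(h)$. So the limit $\ell(g)=\lim\frac1m\log\deg(g^m)\geq0$ exists.

\subsection{Commutative groups}

\begin{lem}\label{growth}
A commutative group $\Gamma$ of automorphisms of $\KK$ preserving $\LL$ has a large subgroup $\Gamma_0$ with the following property. For each $\kappa>0$, every finite subset of $\Gamma_0$ lies in the group generated by a finite symmetric set $S\subseteq\Gamma_0$, with $1\in S$, such that
\begin{equation}\label{slowgrowth}
\textstyle\sum_{g\in S^m}\deg(g)=O(e^{\kappa m}).
\end{equation}
\end{lem}
\begin{proof}
(a) Let $H\subseteq\Gamma$ be finitely generated. The function $\ell$ is subadditive and positively homogeneous, so it extends to a convex function on $H\otimes\RR$. We claim that it is the maximum of at most $d$ linear forms.

Otherwise it has distinct differentials $\chi_0,\dots,\chi_d$ at points $x_0,\dots,x_d$. There are $g_i\in H$ and $c_i\in\RR$ with
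\[
c_i+\chi_i(g_i)>c_j+\chi_i(g_j)\qquad(j\ne i).
\]
Indeed, fix a scalar product and $u\gg0$, take $g_i$ near $u\chi_i$, and put $c_i=-u|\chi_i|^2/2$.

Let $P_j=e^{mc_j}g_j^mA$ and $Q=\sum_jP_j$. Some $i$ satisfies $P_i\cdot Q^{d-1}\le Q^d/(d+1)$, and then Siu's inequality gives $P_i\le d\sum_{j\ne i}P_j$. One index $i$ works for infinitely many $m$. Intersecting with $(h^{-m}A)^{d-1}$ and letting $m\to\infty$, we find
\[
c_i+\ell(g_ih)\le\max_{j\ne i}\big(c_j+\ell(g_jh)\big)\qquad(h\in H).
\]
Take $h$ at bounded distance from $vx_i$ with $v\to\infty$. Then $\ell(g_jh)-\ell(h)$ tends to $\chi_i(g_j)$, a contradiction.

\ps
(b) By (a), the null space of the seminorm $\|g\|=\max(\ell(g),\ell(g^{-1}))$ on $\Gamma\otimes\RR$ has codimension at most $d$. The closure of the image of $\Gamma$ in the quotient is isomorphic to $\RR^p\times\ZZ^q$. The preimage $\Gamma_0$ of $\RR^p$ is large, and it is generated by its elements with $\|g\|<\kappa/2$. If $S$ consists of such elements, commutativity gives $\deg(g)=O(e^{\kappa m/2})$ on $S^m$, and $|S^m|$ grows polynomially.
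\end{proof}

\subsection{An invariant complete set}
A group preserving $\LL$ is \emph{primitive over $\LL$} if it preserves no closed subfield strictly between $\LL$ and $\KK$.

\begin{prop}\label{complete}
There is $\kappa=\kappa(d)>0$ with the following property. Assume that $X_\LL$ is geometrically uniruled. Let $H$ be generated by a finite symmetric set $S\ni1$ satisfying \eqref{slowgrowth}. If $H$ is primitive over $\LL$, then it preserves a complete set of prime divisors of $\KK/\LL$.
\end{prop}
\begin{proof}
We extend scalars to $k=\bar\LL$ and lift the elements of $H$ arbitrarily. The fields and sets defined below are Galois invariant, so they descend to $\KK$.

\ps
(a) \emph{Constants.} Take $\eta,\eps',r$ from Proposition~\ref{model} for $d$ and $\eps=1/2$. Given a pair $(Z,\Delta+\bM)$ of type $(r,\eps')$, let $Y\to Z$ be a $\QQ$-factorial extraction of all exceptional divisors of log discrepancy at most $1$ \cite{BCHM,BZ}. By (B2), applied to $Y\to Z$, the Picard number of $Y$ is at most some integer $\rho=\rho(d)$. Put $\nu=\rho+d$, and choose $\kappa$ with $c_d(e^{2\kappa\nu}-1)<\eta$.

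\ps
(b) \emph{Thresholds.} Put $\bL_m=\sum_{g\in S^m}gA$. Let $\tau_m$ be the least number such that $\bK+\tau_m\bL_m$ is pseudo-effective on all smooth models. Intersecting the trace on $X_k$ with a fixed free rational curve, we get $\tau_m\geq ce^{-\kappa m}$ for some $c>0$. Hence $\tau_{m+\nu}\geq e^{-2\kappa\nu}\tau_m$ for some $m$. Put
\[
\bM_j=\tau_m\bL_{m+j}\qquad(0\le j\le\nu).
\]
Each $\bK+\bM_j$ is pseudo-effective, and $\bM_{j+1}-g\bM_j$ is semiample on a high model for every $g\in S$.

\ps
(c) \emph{Curves.} Let $\KK_j$ be the field of common first integrals of all test curves with $(\bK+\bM_j)\cdot C<\eta$. It is closed, and $g\KK_j\subseteq\KK_{j+1}$ for $g\in S$.

Apply (MF) to $\bM_\nu$ with $\Delta=0$. The threshold satisfies $s\geq e^{-2\kappa\nu}$, and $X'$ is canonical. The curve of Lemma~\ref{test} has $(\bK+s\bM_\nu)\cdot C=0$, so
\[
(\bK+\bM_\nu)\cdot C\le c_d(1/s-1)<\eta .
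\]
Thus $\KK_\nu$ has transcendence degree less than $d$. So two consecutive fields among $\KK_\rho\subseteq\dots\subseteq\KK_{\rho+d}$ coincide. They are $H$-stable, hence equal to $k$, and so $\KK_\rho=k$.

Finitely many curves suffice to cut out $\KK_\rho$. Proposition~\ref{model}, with $\bB=0$, gives a pair $(Z,\Delta+\bM_\rho)$ of type $(r,\eps')$. Let $Y$ be as in (a).

\ps
(d) \emph{Divisors.} Let $\Sigma_j$ be the set of prime divisors which are not in the stable base locus of $K_W+(\bM_j)_W$, where $W$ is any sufficiently high smooth model. This set is admissible. It contains $\Sigma_{Y_j}$ for a good minimal model $Y_j$ of $\bK+\bM_j$, so it is complete. By (b), $g\Sigma_j\subseteq\Sigma_{j+1}$ for $g\in S$.

Every divisor which is exceptional over $Y$ has log discrepancy greater than $1$ for $(Y,\bM_\rho)$, so it is not in $\Sigma_\rho$. Therefore
\[
\Sigma_{Y_0}\subseteq\Sigma_0\subseteq\dots\subseteq\Sigma_\rho\subseteq\Sigma_Y .
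\]
The birational contraction $Y\dashrightarrow Y_0$ contracts fewer than $\rho$ divisors. Hence $\Sigma_j=\Sigma_{j+1}$ for some $j$, and this set is $H$-invariant.
\end{proof}

\section{Commutative groups of birational transformations}\label{comm}
\summary{We prove Theorem~\ref{C}, starting with groups all of whose large subgroups have a dense orbit. The fields $\FF\subseteq\KK$ are as in \S\,\ref{prelim}.}

\subsection{The main case}

\begin{thm}\label{core}
Let $\Gamma\subseteq\Aut(\KK/\FF)$ be commutative, and assume that $\KK^N=\FF$ for every large subgroup $N$. Then $\KK$ is the function field of a torsor under a connected commutative affine $\FF$-group $G$, and $\Gamma$ is a dense subgroup of $G(\FF)$.
\end{thm}
\begin{proof}
We use induction on the transcendence degree $n$ of $\KK/\FF$, and assume $n\geq1$.

\ps
(a) \emph{It suffices to find a locally bounded large subgroup.} By Lemma~\ref{witness}, such a subgroup contains a bounded group $H$ with $\KK^H=\FF$. The commutative group $G=\overline H$ has a dense orbit, on which it acts simply transitively. So $G$ is connected and is its own centralizer among birational transformations. Hence $\Gamma\subseteq G(\FF)$. Let $G_{\rm aff}$ be the largest connected affine subgroup of $G$. By (F2), $\Gamma\cap G_{\rm aff}$ is large, so the hypothesis gives $G=G_{\rm aff}$.

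We may therefore replace $\Gamma$ by a large subgroup at any time.

\ps
(b) \emph{The group $\Gamma$ preserves an admissible set $\Sigma$.} Fix a model $W$ and a finitely generated $H\subseteq\Gamma$ with $\KK^H=\FF$. Consider the $H$-orbits which meet both $\Sigma_W$ and its complement in infinite sets. They meet $\partial$, so they are finite in number, and $\Gamma$ permutes them. If $HE$ is such an orbit, the stabilizer $\Gamma_E$ is large, because $H\Gamma_E$ has finite index. But $\Gamma_E$ fixes every element of $HE$, which contradicts Lemmas~\ref{witness} and~\ref{periodic}. So there is no such orbit.

Let $\Sigma$ be the union of the infinite $H$-orbits which lie in $\Sigma_W$ up to finitely many elements. It is $\Gamma$-invariant, and it is admissible by Lemma~\ref{periodic}.

\ps
(c) \emph{A primitive fibration.} Among the closed subfields $\FF\subseteq\LL\subsetneq\KK$ which are stable under a large subgroup, choose one of maximal transcendence degree. We may assume that $\Gamma$ preserves $\LL$. Then every large subgroup is primitive over $\LL$.

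By induction, $\Gamma$ acts on $\LL$ through a dense subgroup of a connected affine group. So it acts regularly on a smooth projective model $B$ of $\LL$, preserves the class of a very ample divisor $A_B$, and fixes each element of the finite set $\Sigma_B\setminus\Sigma_\LL$.

Let $X_\LL$ and $d$ be as in \S\,\ref{slow}. The maximal rationally connected fibration of $X_\LL$ is canonical, and its base is not uniruled \cite{GHS}. By primitivity, $X_\LL$ is geometrically either non-uniruled or rationally connected.

\ps
(d) \emph{The non-uniruled case.} Over $\bar\FF$, take a smooth projective model $\pi\colon W\to B$ of $\KK$ and an ample divisor $A_W$. Put $D=K_W+2n\,\pi^*A_B$. By \cite{BDPP}, $K_W$ is pseudo-effective over $B$. So $K_W+\gamma A_W$ has a minimal model $Y_\gamma$ over $B$ for each rational $\gamma>0$. By the bound $2n$ on the length of extremal rays, $D+\gamma A_W$ is nef on $Y_\gamma$. Hence $D$ is pseudo-effective.

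Let $\Sigma'$ be the set of prime divisors $E$ whose asymptotic multiplicity $\sigma_E(D)$ \cite[Ch.~III]{Na} vanishes on one, hence every, such model $W$ carrying $E$. This set is admissible, and it is invariant under $\Gamma$ and the Galois group. The finitely many divisors of $W$ outside $\Sigma'$ are contracted on $Y_\gamma$ when $\gamma$ is small. So $\Sigma'$ is complete.

By (F1), a large subgroup acts trivially on $\Cl(\Sigma')$. It maps a very ample linear system to linear systems of constant degree on $Y_\gamma$, so it is bounded. From now on, $X_\LL$ is geometrically rationally connected.

\ps
(e) \emph{An equivariant model of the generic fiber.} By (F1), we may assume that $\Gamma$ acts trivially on $\Cl(\Sigma^h)$, and then that $\Gamma=\Gamma_0$ in Lemma~\ref{growth}. A closed intermediate field is determined by its annihilator in $\Der(\KK/\LL)$. So Lemmas~\ref{witness} and~\ref{growth} give a finitely generated subgroup $H$ with $\KK^H=\FF$ which is primitive over $\LL$ and satisfies \eqref{slowgrowth} for $\kappa=\kappa(d)$. By Proposition~\ref{complete}, $H$ preserves a complete set $\Sigma'$ for $\KK/\LL$. We may enlarge $\Sigma'$ so that it contains $\Sigma^h$.

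Let $H'\subseteq H$ be the subgroup of finite index which fixes $\Sigma'\setminus\Sigma^h$ pointwise, and let $\alpha\in\Cl(\Sigma')$ be the class of $A$. For $g\in H'$, the class $\beta_g=g\alpha-\alpha$ is a combination of elements of $\Sigma'\setminus\Sigma^h$. So $g\mapsto\beta_g$ is additive, and $g^m\alpha=\alpha+m\beta_g$ for all $m\in\ZZ$.

On a projective model whose divisors lie in $\Sigma'$, the degree of $g^m\alpha$ is positive and affine in $m$. It is therefore constant. Hence the mobile systems $g^m|A|$ have bounded degree on any smooth projective model which carries $\Sigma'$. Such a model is rationally connected, so it has finitely many effective divisor classes of bounded degree. Thus each $\beta_g$ is torsion, and the orbit $H\alpha$ is finite.

The sum of this orbit is an invariant class. Its linear system is birational, and it is finite dimensional because $\Sigma'$ is complete. Normalizing the image, we get a normal projective model $Y$ of $\KK/\LL$ on which $H$ acts by semilinear automorphisms preserving an ample class. Let $\mathcal Y$ be the set of all such models.

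\ps
(f) \emph{A transitive algebraic group normalized by $\Gamma$.} For $Y\in\mathcal Y$, the group $\Aut(Y)^\circ$ is affine, because $Y$ is rationally connected. We claim that it has a dense orbit.

Embed $Y$ in $\PP^q_\LL$ by an invariant class, and spread it out to a family $(Y_b)$ over an open subset of $B$. Send $y\in Y_b$ to the point $(Y_b,y)$ of ${\rm Hilb}(\PP^q)\times\PP^q$. Compose with the Rosenlicht quotient by $\PGL_{q+1}$ of the closure of the saturation of the image. The resulting rational map is $H$-invariant, hence constant. So two general points of a general fiber are related by an automorphism of that fiber, as claimed.

Put $\lie_Y=H^0(Y,T_Y)\subseteq\Der(\KK/\LL)$. Two models $Y,Y'\in\mathcal Y$ are dominated by their normalized graph $Y''\in\mathcal Y$, and $\lie_{Y''}\subseteq\lie_Y\cap\lie_{Y'}$. So there is a smallest algebra $\lie=\lie_Y$. Since $\Gamma$ commutes with $H$, it permutes $\mathcal Y$. Therefore $\Gamma$ preserves $\lie$ and normalizes $J=\Aut(Y)^\circ$. It acts by semilinear automorphisms on the open orbit $O$ of $J$.

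\ps
(g) \emph{After shrinking $\Gamma$, there is a stable $\LL$-subspace $V$ of $\KK$, or of $\bigwedge^d\Der(\KK/\LL)$, with $2\le\dim V<\infty$.}

If $\dim\lie>d$, let $V$ be the image of $\bigwedge^d\lie$. Its elements are the Pl\"ucker coordinates of the isotropy subalgebra of a general point. This subalgebra is non-zero and the action is faithful, so it varies with the point. Hence $\dim V\geq2$.

If $\dim\lie=d$, then $O$ is affine. When $J$ is unipotent, take $V=\{\varphi\in\OOO(O)\mid\lie\varphi\subseteq\LL\}$. Otherwise $\OOO(O_{\bar\LL})$ contains a non-trivial simple $J_{\bar\LL}$-module, which occurs with finite multiplicity. The constants and all copies of its Galois conjugates span a space defined over $\LL$, and we call it $V$. The lifts of elements of $\Gamma$ to $\KK\bar\LL$ act on the weight lattice of $J/R_u(J)$. They act through a finite-by-commutative group, which is finitely generated by (F1). So the elements of a large subgroup act on highest weights like elements of the Galois group, and they preserve $V$.

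\ps
(h) \emph{Conclusion.} By \S\,\ref{bundles}, $V$ is a $\Gamma$-bundle. Let $D\in\Sigma_B\setminus\Sigma_\LL$. The group $\Gamma$ acts by cellular isometries on the extended Bruhat--Tits building of norms on the completion of $V$ at $D$. This is a finite dimensional CAT(0) complex with finitely many shapes of cells. By \cite{Br}, these isometries are semisimple and their translation lengths form a discrete set. Each finitely generated subgroup of $\Gamma$ acts by translations on an invariant flat \cite[Ch.~II.7]{BH}. So translation length extends to a Euclidean seminorm of finite rank on $\Gamma\otimes\RR$, for which the image of $\Gamma$ is discrete. Hence the elliptic elements form a large subgroup, and its finitely generated subgroups have bounded orbits.

Intersect these subgroups over the finitely many $D$. By $(*)$, we obtain a large subgroup whose finitely generated subgroups are bounded on $V$. They are then bounded on the field generated over $\LL$ by the quotients of elements of $V$. The algebraic closure of this field in $\KK$ is $\Gamma$-stable and differs from $\LL$, so it is $\KK$. We have found a locally bounded large subgroup, and (a) concludes the proof.
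\end{proof}

\subsection{Proof of Theorem~\ref{C}}
Put $\KK=\FF(X)$.

(1) Choose a large subgroup whose field of invariants has maximal transcendence degree, and let $\LL$ be the algebraic closure of that field in $\KK$. Then $\LL$ is the union of the fields of invariants of all large subgroups, so the normalizer of $\Gamma$ preserves it. The kernel $N$ of the action of $\Gamma$ on $\LL$ is large. Theorem~\ref{core} applies to $N\subseteq\Aut(\KK/\LL)$ and gives $G$. As $G$ is the closure of $N$, it is normalized by the normalizer of $\Gamma$.

(2) By Lemma~\ref{witness}, the centralizer of $\Gamma$ contains a finitely generated group $H$ with $\KK^H=\FF$. Write $G=T\times U$ with $T$ a torus and $U$ a vector group. The group $H$ acts semilinearly on $G$ and fixes both components $t(g)$ and $u(g)$ of each $g\in N$. The space $U(\LL)^H$ has finite dimension over $\FF$, so the $u(g)$ have bounded height.

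Let $B$ be a normal projective model of $\LL$, and let $\LL'$ be the splitting field of $T$. For $g\in N$, consider the prime divisors of $\LL$ having an extension to $\LL'$ at which $\chi(t(g))$ is not a unit, for some character $\chi$. They form an $H$-invariant set which meets $\Sigma_B$ in a finite set. By Lemma~\ref{periodic}, this intersection lies in a finite set independent of $g$. So, for $g$ in a large subgroup, all the functions $\chi(t(g))$ are constant. This subgroup is bounded, and we take for $G_0$ the identity component of its closure. \qed

\section{Solvable groups}\label{solv}
\summary{We show that a solvable group which is not polycyclic normalizes a torus or a vector group over a subfield, and conclude by induction on the dimension.}

\subsection{Commutative normal subgroups and proof of Theorem~\ref{D}}

\begin{lem}\label{normal}
If a solvable group $\Gamma\subseteq\Aut(\KK/\FF)$ is not polycyclic, it has a commutative normal subgroup which is not finitely generated.
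\end{lem}
\begin{proof}
Assume that all commutative normal subgroups are finitely generated.

\ps
(a) Let $A$ be a maximal commutative normal subgroup. Let $N\supseteq A$ be maximal among the normal subgroups which centralize $A$ and satisfy $[N,N]\subseteq A$. The centralizer of $N$ is $A$. Otherwise, by solvability, it contains a normal subgroup $A_1\supsetneq A$ of $\Gamma$ with $[A_1,A_1]\subseteq A$. Then $A_1\subseteq N$ by maximality, so $A_1$ is commutative, which is impossible. Thus $\Gamma/A$ embeds in $\Aut(N)$. By (F1), the nilpotent group $N$ is not finitely generated.

\ps
(b) Let $\LL$ be the algebraic closure of $\KK^N$ in $\KK$, and let $N_1\subseteq N$ be the kernel of the action on $\LL$. It is normal in $\Gamma$ and has finite index in $N$. Choose a finitely generated $H\subseteq N_1$ with $\KK^H=\LL$. Its centralizer $N_2$ in $N_1$ is the kernel of the commutator map $N_1\to\Hom(H,A)$, so $N_2$ is not finitely generated. A maximal commutative subgroup $A_2\subseteq N_2$ is not finitely generated either, because $N_2/A_2$ embeds in $\Hom(A_2,A)$.

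\ps
(c) By Theorem~\ref{C}(2) over $\LL$, some connected algebraic $\LL$-group $G_0$ meets $A_2$ in a large subgroup $A_3$ of $A_2$. Choose $G_0$ of minimal dimension, so that every large subgroup of $A_3$ is dense in $G_0$. An element $g\in N_1$ centralizes the kernel of $[g,\cdot\,]\colon A_3\to A$, which is large in $A_3$. Since $g$ fixes $\LL$, it centralizes $G_0$. So $A_3$ lies in the center of $N_1$. This center is a commutative normal subgroup of $\Gamma$ which is not finitely generated, a contradiction.
\end{proof}

\begin{prop}\label{step}
Let $\Gamma\subseteq\Aut(\KK/\FF)$ be solvable and not polycyclic. There is a stable closed subfield $\LL\subsetneq\KK$ such that $\KK/\LL$ is the function field of a torsor under a torus or a vector group normalized by $\Gamma$.
\end{prop}
\begin{proof}
Apply Theorem~\ref{C}(1) to the subgroup given by Lemma~\ref{normal}. The group $G=T\times U$ is non-trivial and normalized by $\Gamma$. Take for $\LL$ the field of invariants of a non-trivial factor.
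\end{proof}

Theorem~\ref{D} follows from Proposition~\ref{step} by induction on the dimension.

\subsection{Groups preserving an admissible set}

\begin{thm}\label{pseudo}
A solvable group $\Gamma\subseteq\Aut(\KK/\FF)$ which preserves an admissible set has a locally bounded large subgroup.
\end{thm}
\begin{proof}
We use induction on the transcendence degree $n$. If $\Gamma$ is polycyclic, take the trivial subgroup. Otherwise let $\LL$ be as in Proposition~\ref{step}, and let $O$ be the torsor, of dimension $d\geq1$. Since $\Gamma$ preserves $\Sigma_\LL$, a large subgroup $N_1$ is locally bounded on $\LL$.

\ps
(a) \emph{Vector groups.} The affine functions on $O$ form a $\Gamma$-bundle $V\subseteq\KK$, which generates $\KK$. Put $V'=V/\LL$. The function field of $\PP(V')$ has transcendence degree $n-1$ and carries an invariant admissible set. By induction we may assume that $N_1$ is locally bounded on it, and by Lemma~\ref{neat} that $N_1$ is neat on $\LL$. Let $N$ consist of the elements of $N_1$ which are bounded on $\det V'$. This set is invariant under conjugation by $\Gamma$, so it is a large subgroup by Lemma~\ref{line}.

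Let $H\subseteq N$ be finitely generated. Its matrices on $V'$ have bounded height up to scalars, and their determinants have bounded height. So $H$ is bounded on $V'$. By neatness, there is a model $B$ as in $(*)$. At each $D\in\Sigma_B\setminus\Sigma_\LL$, lift a basis of an invariant lattice of $V'$ to $V$. Add to it an element of $\LL$ whose pole at $D$ has sufficiently high order. The resulting lattice is preserved by the finitely many generators of $H$ and their inverses. Hence $H$ is bounded on $V$, and so on $\KK$.

\ps
(b) \emph{Tori.} Let $\LL'$ be the splitting field of the torus and $\Lambda\simeq\ZZ^d$ its character group. Put $\KK'=\KK\otimes_\LL\LL'$, and let $\Gamma'$ be the group of all lifts of elements of $\Gamma$ to $\KK'$. It is an extension of $\Gamma$ by a finite group, hence virtually solvable, and it preserves an admissible set. By (F1) and Lemma~\ref{neat}, there is a normal subgroup $N_2\subseteq\Gamma'$ with virtually polycyclic quotient which acts trivially on $\Lambda$ and on the constants of $\LL'$, and which is neat on $\LL'$.

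For $\chi\in\Lambda$, the eigenspace $V_\chi\subseteq\KK'$ is an $N_2$-bundle of rank one over $\LL'$. Let $N'$ consist of the elements of $N_2$ which are bounded on every $V_\chi$. It suffices to impose this for a basis of $\Lambda$. By Lemma~\ref{line}, $N'$ is a normal subgroup of $\Gamma'$ and $N_2/N'$ is finitely generated and commutative. Moreover $N'$ is locally bounded on $\KK'$, since the $V_\chi$ generate this field. The image of $N'$ in $\Gamma$ is the required subgroup.
\end{proof}

\subsection{Proofs of Theorem~\ref{A} and Corollary~\ref{B}}\label{proofA}
For affine varieties, the following lemma is due to Kraft \cite{Kr}.

\begin{lem}\label{regular}
Let a connected algebraic group $G$ act rationally on $X$. If a dense subgroup $H$ acts by automorphisms, then the action of $G$ is regular.
\end{lem}
\begin{proof}
Let $\bar X$ be a compactification of $X$, and let $Z\subseteq G\times X\times\bar X$ be the closure of the graph of the action. For $g$ in a dense open subset of $G$, the fiber $Z_g$ is integral and is the closure of the graph of $g$. Choose $h\in H$ in this subset. The proper birational morphism $Z\to G\times X$ has a single reduced point over each point of $\{h\}\times X$, so it is an isomorphism near this subvariety. Hence the action map is defined along $\{h\}\times X$. Its indeterminacy locus is closed and stable under left translations by $H$, hence by $G$. So it is empty.
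\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $\FF$ be a finitely generated field of definition, and put $\KK=\FF(X)$. The prime divisors of the smooth locus of $X$ form an invariant admissible set. By Theorem~\ref{pseudo} and Lemma~\ref{neat}, $\Gamma$ has a neat large subgroup $N$. Since $N$ is countable, it is an increasing union of finitely generated groups $H_i$ whose closures $G_i$ are connected. These groups are solvable, and they are algebraic subgroups of $\Aut(X)$ by Lemma~\ref{regular}. Each conjugate of $H_i$ by an element of $\Gamma$ lies in some $H_j$. So $\Gamma$ normalizes $\GGG=\bigcup_iG_i$, which contains $N$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{B}]
Keep the notation of the previous proof. The unipotent radical $U_i$ of $G_i$ contains every unipotent subgroup of $G_i$, so $U_i=G_i\cap U_{i+1}$. The quotients $G_i/U_i$ form an increasing sequence of semi-abelian varieties. Their dimensions are bounded by \cite[Lemma~6.1]{CKRS}, so the sequence stabilizes at some $S$. The group $\Gamma$ normalizes $\UUU=\bigcup_iU_i$ and acts on $\GGG/\UUU=S$ by algebraic group automorphisms.

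Polycyclic groups are finitely presented and $\Gamma$ is finitely generated. So $\Gamma\cap\GGG$ is generated by finitely many conjugacy classes of $\Gamma$. Its image in $S$ therefore lies in a finitely generated module over $\End(S)$. The additive group of $\End(S)$ is finitely generated, hence so is this image. It follows that $\Gamma/(\Gamma\cap\UUU)$ is polycyclic.
\end{proof}

\end{document}
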